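\documentclass{amsart}

\usepackage{parskip}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\newcommand{\modcat}{\text{-}\mathrm{mod}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\iso}{\xrightarrow{\ \sim\ }}

\title[Perverse Equivalences for General Linear Groups]{Perverse Equivalences and Brou\'{e}'s Conjecture for General Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

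\begin{abstract}
We prove that, in non-defining characteristic, every block of $\GL_n(q)$ with abelian defect groups is related to its Brauer correspondent by a single perverse equivalence. For a unipotent block the filtration comes from the dominance order, and the perversity function is an explicit count of hooks. We also construct self-perverse equivalences of these blocks, and apply the method to a family of blocks of symmetric groups.
\end{abstract}

\maketitle

\section{Introduction}

Brou\'{e}'s Abelian Defect Group Conjecture \cite{broue} predicts that a block with abelian defect groups is derived equivalent to its Brauer correspondent. For a finite group of Lie type in non-defining characteristic more is expected: there should be an equivalence which is \emph{perverse} in the sense of Chuang and Rouquier \cite{CR-perverse}; see \cite{rouquier-icm}, \cite{craven-rouquier}, \cite{craven-DL}. This is a much stronger statement. A perverse equivalence matches up the simple modules of the two algebras, and either algebra can be recovered from the other, up to Morita equivalence, from an ordering of the simple modules and an integer for each of them.

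Perverse equivalences with the Brauer correspondent are known for blocks with cyclic defect groups \cite{rickard}, \cite{craven-cyclic}, and for a number of blocks with small defect groups, largely by computation \cite{craven-rouquier}, \cite{craven-DL}. When the characteristic divides $q-1$, Puig \cite{puig} obtains Morita equivalences. For work in defining characteristic, see \cite{wong}.

For the groups $\GL_n(q)$, Brou\'{e}'s conjecture itself is a theorem of Chuang and Rouquier \cite{CR-sl2}. They pass from an arbitrary unipotent block to a Rouquier block along a chain of Rickard complexes, and then use the description of Rouquier blocks due to Turner \cite{turner} and Miyachi \cite{miyachi}, which follows that of Chuang and Kessar \cite{chuang-kessar} for symmetric groups. Each link of the chain is perverse, but the filtration changes from one link to the next, and the number of links is unbounded. Such a composite has no formal reason to be perverse. The composite attached to the longest element of a finite Weyl group is perverse, by \cite{HLLY}, but the Weyl group here is affine. To our knowledge, the perverse form of the conjecture has remained open for $\GL_n(q)$. We prove it in Corollary \ref{cor:allblocks}.

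\begin{thm*}
Let $k$ be an algebraically closed field of characteristic $\ell>0$, with $\ell\nmid q$. Every block of $k\GL_n(q)$ with abelian defect groups is perversely equivalent to its Brauer correspondent.
\end{thm*}

The essential case is that of a unipotent block, with $q$ of order $e\ge 2$ modulo $\ell$. The simple modules are then labelled by partitions. We view a hook of a partition as a pair $(x,z)$ consisting of a bead $x$ and a smaller gap $z$ on an abacus with $e$ runners. Number the runners by any bijection $y:\Z/e\to\{0,\ldots,e-1\}$, and set
\[
\pi_y(\lambda)=\sum_{\substack{\text{hooks }(x,z)\text{ of }\lambda\\ y(x)=y(z)}} y(x)\;+\;\#\{\text{hooks }(x,z)\text{ of }\lambda : y(x)>y(z)\}.
\]
Our main result, Theorem \ref{thm:main}, gives for every $y$ an equivalence which is perverse relative to the reverse dominance order, with perversity function $\pi_y$. These are not the functions which Craven \cite{craven-DL} conjectures to come from the cohomology of Deligne--Lusztig varieties, and we make no claim about that cohomology.

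Our starting point was the work of Grant \cite{grant} and Dabson \cite{dabson} on perverse equivalences from an algebra to itself. Dabson studies two such equivalences for blocks of $\Sym_6$ and $\Sym_8$ in characteristic $3$, relates the second to an equivalence of Craven and Rouquier with the Brauer correspondent, and raises the possibility that these examples are peculiar to small characteristic. If one allows filtrations with more than two steps, then self-perverse equivalences occur systematically for general linear groups. The following is Theorem \ref{thm:self}.

\begin{thm*}
Let $B$ be a unipotent block of $k\GL_n(q)$ with abelian defect groups, with $e\ge2$. For every $j\in\Z/e$ there is an autoequivalence of $D^b(B)$ which is self-perverse relative to the reverse dominance order, with perversity function
\[
\lambda\longmapsto 2\sum_{t\,:\,\lambda_t-t\equiv j}\lambda_t .
\]
\end{thm*}

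The idea of the proofs is to follow the images of the simple modules of the Brauer correspondent along the chain of Rickard complexes. These images lift to the derived category of the $q$-Schur algebra, where they form an exceptional collection. Suppose that this collection is unitriangular with respect to the simple modules of one block in the chain. The $\mathfrak{sl}_2$-action responsible for the next link has a filtration, studied by Losev \cite{losev}, whose layers categorify tensor powers of the natural representation. We show that in each layer the collection is forced to consist of the standard objects, or of the costandard objects. By a theorem of Losev, the Rickard complex or its inverse exchanges the two, and it follows that unitriangularity passes to the next block. The objects which arise are analogues of Irving's shuffled Verma modules \cite{irving}, and our use of exceptional collections is in the spirit of \cite{bezrukavnikov}.

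Sections \ref{sec:background} and \ref{sec:fock} collect what we need on perverse equivalences, partitions and categorifications. The two theorems above are proved in Section \ref{sec:main}. In Section \ref{sec:symm} we prove the analogue of the first for those blocks of symmetric groups whose shortest or longest runner is far from the others. We leave open the case of an arbitrary block of a symmetric group.

\section{Background}\label{sec:background}

Throughout, $k$ is an algebraically closed field of characteristic $\ell>0$, and $(K,\OO,k)$ is an $\ell$-modular system, large enough for the groups considered. Algebras and modules over $k$ are finite-dimensional. Complexes are graded homologically, so that $H_n(M[n])=M$ for a module $M$. We write $\Hom^*(X,Y)=\bigoplus_n\Hom(X,Y[n])$, and $\langle\mathcal{X}\rangle$ for the thick subcategory generated by a set of objects $\mathcal{X}$. A derived equivalence is \emph{standard} if it is given by a complex of bimodules. An \emph{ideal} of a poset is a downward closed subset.

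\subsection{Perverse equivalences}

Let $\mathcal{A}$ be the module category of an algebra, with simple objects $L(\lambda)$ indexed by a poset $(\Lambda,\le)$. For $I\subset\Lambda$, let $\mathcal{A}_I$ be the Serre subcategory generated by the $L(\lambda)$ with $\lambda\in I$, and let $D_I(\mathcal{A})$ be the subcategory of $D^b(\mathcal{A})$ of complexes with homology in $\mathcal{A}_I$. Let $\mathcal{B}$ be a second such category, whose simple objects are indexed by the same poset.

\begin{defn}[\cite{CR-perverse}]
Let $\pi:\Lambda\to\Z$. An equivalence $\Phi:D^b(\mathcal{A})\iso D^b(\mathcal{B})$ is \emph{perverse relative to $(\le,\pi)$} if, for every enumeration $\lambda_1,\ldots,\lambda_r$ of $\Lambda$ refining $\le$, the following hold for the sets $I_t=\{\lambda_1,\ldots,\lambda_t\}$.
\begin{enumerate}[label=(\roman*)]
\item $\Phi$ restricts to equivalences $D_{I_t}(\mathcal{A})\iso D_{I_t}(\mathcal{B})$.
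\item $\Phi[-\pi(\lambda_t)]$ induces an equivalence $\mathcal{A}_{I_t}/\mathcal{A}_{I_{t-1}}\iso\mathcal{B}_{I_t}/\mathcal{B}_{I_{t-1}}$.
\end{enumerate}
If $\mathcal{A}=\mathcal{B}$, with the same indexing on both sides, then $\Phi$ is \emph{self-perverse}.
\end{defn}

We will detect perversity by means of the following notion.

\begin{defn}
A collection $(Y_\lambda)_{\lambda\in\Lambda}$ in $D^b(\mathcal{A})$ is \emph{triangular} if, for every $\lambda$, the simple object $L(\lambda)$ occurs once in $H_0(Y_\lambda)$, and all other composition factors of $\bigoplus_nH_n(Y_\lambda)$ are of the form $L(\mu)$ with $\mu<\lambda$.
\end{defn}

\begin{lem}\label{lem:criterion}
Let $(X_\lambda)$ and $(Y_\lambda)$ be triangular collections in $D^b(\mathcal{A})$ and $D^b(\mathcal{B})$.
\begin{enumerate}[label=(\roman*)]
\item For every ideal $I$, we have $\langle X_\lambda:\lambda\in I\rangle=D_I(\mathcal{A})$.
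\item An equivalence $\Phi$ with $\Phi(X_\lambda)\cong Y_\lambda[\pi(\lambda)]$ for all $\lambda$ is perverse relative to $(\le,\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\lambda$ is maximal in $I$, then $X_\lambda$ lies in $D_I(\mathcal{A})$ and is isomorphic to $L(\lambda)$ modulo $D_{I\setminus\{\lambda\}}(\mathcal{A})$. This gives (i) by induction on $|I|$.

By (i), the functor $\Phi$ restricts to the subcategories $D_{I_t}$. The equivalence which $\Phi[-\pi(\lambda_t)]$ induces between the quotients $D_{I_t}/D_{I_{t-1}}$ sends $L(\lambda_t)$ to $L(\lambda_t)$. On each side the Serre quotient is the heart of the induced $t$-structure, and is the extension closure of $L(\lambda_t)$. This gives (ii).
\end{proof}

\subsection{Highest weight categories}\label{subsec:hw}

Let $\C$ be a highest weight category with finite poset $\Lambda$, standard objects $\Delta(\lambda)$ and costandard objects $\nabla(\lambda)$. We use the following standard facts \cite{CPS}.

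The spaces $\Hom^*(X,Y)$ in $D^b(\C)$ are finite-dimensional. The category $\C$ is a highest weight category, with the same standard and costandard objects, for any refinement of the order. We have $\Hom^*(\Delta(\lambda),\Delta(\lambda))=k=\Hom^*(\nabla(\lambda),\nabla(\lambda))$, and $\Hom^*(\Delta(\lambda),\nabla(\mu))=0$ for $\lambda\neq\mu$. The spaces
\[
\Hom^*(\Delta(\lambda),\Delta(\mu)),\qquad \Hom^*(\Delta(\lambda),L(\mu)),\qquad \Hom^*(L(\mu),\nabla(\lambda))
\]
vanish unless $\lambda\le\mu$.

If $I\subset J$ are ideals, then $\C_J/\C_I$ is a highest weight category with poset $J\setminus I$, whose standard and costandard objects are the images of those of $\C$. The natural functors give equivalences
\[
D^b(\C_J)\iso D_J(\C),\qquad D_J(\C)/D_I(\C)\iso D^b(\C_J/\C_I).
\]

\subsection{The abacus}\label{subsec:abacus}

Fix $e\ge2$. The \emph{beads} of a partition $\lambda$ are the integers $\lambda_t-t$ for $t\ge1$, and the other integers are its \emph{gaps}. The \emph{runners} are the residue classes modulo $e$. A \emph{hook} is a pair $(x,z)$ with $x$ a bead, $z$ a gap and $x>z$. The bead $\lambda_t-t$ lies in exactly $\lambda_t$ hooks.

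Let $w_j(\lambda)$ be the number of hooks with both ends on runner $j$, so that $\sum_jw_j(\lambda)$ is the $e$-weight of $\lambda$. Let $\Lambda_{\tau,w}$ be the set of partitions with $e$-core $\tau$ and $e$-weight $w$. We always take $w\ge1$, since our results are trivial in weight zero. Write $g_j(\tau)$ for the least gap of $\tau$ on runner $j$. We call runner $j$ \emph{shorter} than runner $j'$ if $g_j(\tau)<g_{j'}(\tau)$.

\begin{lem}\label{lem:far}
Let $\lambda\in\Lambda_{\tau,w}$.
\begin{enumerate}[label=(\roman*)]
\item If $g_{j'}(\tau)-g_j(\tau)>(w-1)e$, then no hook of $\lambda$ has its bead on runner $j$ and its gap on runner $j'$.
\item If this inequality holds for all $j'\ne j$, and $w_j(\lambda)=0$, then $\lambda$ is $e$-regular.
\end{enumerate}
\end{lem}

\begin{proof}
A hook $(x,z)$ as in (i) would give
\[
g_{j'}(\tau)-w_{j'}(\lambda)e\le z<x\le g_j(\tau)+(w_j(\lambda)-1)e,
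\]
and so $g_{j'}(\tau)-g_j(\tau)<(w-1)e$. In the situation of (ii), it follows that no bead on runner $j$ lies in a hook. Hence there are no $e$ consecutive beads larger than a gap.
\end{proof}

Adding a node of content $c$ to $\lambda$ moves a bead from $c-1$ to $c$. The node is an \emph{$i$-node} if $c\equiv i \pmod e$. Let $a_i(\lambda)$ and $r_i(\lambda)$ be the numbers of addable and removable $i$-nodes. Their difference is constant on $\Lambda_{\tau,w}$.

Let $s_i$ be the permutation of $\Z$ exchanging $c-1$ and $c$ for every $c\equiv i$. It exchanges the runners $i-1$ and $i$. On partitions it adds all addable $i$-nodes and removes all removable ones, and it maps $\Lambda_{\tau,w}$ bijectively onto $\Lambda_{s_i\tau,w}$.

Given an injective function $y:\Z/e\to\Z$, we set
\[
h_y(\lambda)=\sum_{j}y(j)w_j(\lambda),\qquad
\pi_y(\lambda)=h_y(\lambda)+\#\{\text{hooks }(x,z)\text{ of }\lambda:y(x)>y(z)\}.
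\]
The permutation $s_i$ changes the relative order of a bead and a gap only if they are the pair $\{c-1,c\}$ belonging to an addable or removable $i$-node. Therefore $h_{ys_i}(s_i\lambda)=h_y(\lambda)$, and
\begin{equation}\label{eq:pi}
\pi_{ys_i}(s_i\lambda)-\pi_y(\lambda)=\varepsilon_{i,y}(\lambda):=
\begin{cases}
a_i(\lambda)&\text{if }y(i-1)>y(i),\\
-r_i(\lambda)&\text{if }y(i-1)<y(i).
\end{cases}
\end{equation}

\section{Categorifications of the Fock Space}\label{sec:fock}

\subsection{General linear and symmetric groups}

We treat two cases together.

In the \emph{linear case}, $G_n=\GL_n(q)$, where $q$ has order $e\ge2$ modulo $\ell$. We write $\chi_\lambda$ for the unipotent character labelled by $\lambda$, with $\chi_{(n)}$ trivial, and $\mathcal{U}_n$ for the category of modules in the unipotent blocks of $kG_n$. Let $u_n\in KG_n$ be the sum of the central idempotents of the $\chi_\lambda$, and let $\C_n$ be the category of modules over $k\otimes_\OO(\OO G_nu_n)$. This is a full subcategory of $\mathcal{U}_n$, closed under subquotients and containing all its simple objects. By \cite{takeuchi} and \cite[Chapter 3]{BDK}, it is equivalent to the module category of the $q$-Schur algebra $S_q(n,n)$. Let $f:\C_n\to\mathcal{U}_n$ be the inclusion.

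In the \emph{symmetric case}, $G_n=\Sym_n$ and $e=\ell$ is odd. The $\chi_\lambda$ are the irreducible characters, $\mathcal{U}_n=kG_n\modcat$, and $\C_n$ is the module category of the Schur algebra $S(n,n)$. Let $f:\C_n\to\mathcal{U}_n$ be the Schur functor, twisted by the sign representation.

In both cases, $\Delta(\lambda)\in\C_n$ denotes the Weyl module whose highest weight is the conjugate of $\lambda$, and $L(\lambda)$ denotes its head. Then $f\Delta(\lambda)$ is the reduction of a lattice with character $\chi_\lambda$. In the symmetric case it is the Specht module, and $fL(\lambda)$ is its simple head if $\lambda$ is $e$-regular, and is zero otherwise.

The characters $\chi_\lambda$ with $\lambda\in\Lambda_{\tau,w}$ are those in a single block $B_{\tau,w}$, which has abelian defect groups exactly when $w<\ell$; see \cite{FS-blocks} for the linear case. Let $C$ be a Sylow $\ell$-subgroup of $G_e$, which is cyclic. Put $d=e$ in the linear case and $d=e-1$ in the symmetric case. For $w<\ell$, the Brauer correspondent of $B_{\tau,w}$ is Morita equivalent to
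\[
N_w=k[C\rtimes \Z/d]\wr\Sym_w,
\]
where $\Z/d$ acts faithfully on $C$; see \cite[Section 7]{CR-sl2}.

We need a weaker order than dominance. For $t>0$, put $\nu(t)=0$ if $e\nmid t$, and $\nu(t)=1+v_\ell(t/e)$ otherwise, where $v_\ell$ is the $\ell$-adic valuation.

\begin{defn}\label{defn:move}
A \emph{move} on a partition replaces two beads $a>b$ by two gaps $a+t$ and $b-t$, where $t>0$ and $\nu(t)\ne\nu(a-b+t)$. We write $\mu\le\lambda$ if $\mu$ is obtained from $\lambda$ by a sequence of moves.
\end{defn}

For a move, $e$ divides $t$ or $a-b+t$, so moves preserve the core and the weight. If $\mu\le\lambda$, then $\mu$ dominates $\lambda$.

The Jantzen sum formula, in the form of James and Mathas \cite{james-mathas}, writes the sum of the proper terms of the Jantzen filtration of $\Delta(\lambda)$ as an integral combination of the classes $[\Delta(\mu)]$ with $\mu$ obtained from $\lambda$ by one move. By induction, the composition factors $L(\mu)$ of $\Delta(\lambda)$ all have $\mu\le\lambda$. Since $\Delta(\lambda)$ and $\nabla(\lambda)$ have the same composition factors, $\C_n$ is a highest weight category for $\le$. Unless another order is named, triangularity refers to this one. We write $\C_{\tau,w}$ for the summand of $\C_n$ with poset $\Lambda_{\tau,w}$.

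Set $\C=\bigoplus_n\C_n$ and $\mathcal{U}=\bigoplus_n\mathcal{U}_n$. For each $i\in\Z/e$, both categories carry $\mathfrak{sl}_2$-categorifications in the sense of \cite{CR-sl2}, given by exact biadjoint functors $E_i$ and $F_i$, and $f$ is compatible with them. Moreover,
\begin{equation}\label{eq:branch}
\parbox{0.85\textwidth}{$F_i\Delta(\lambda)$ and $E_i\Delta(\lambda)$ are filtered by the $\Delta(\mu)$, once each, with $\mu$ obtained from $\lambda$ by respectively adding and removing an $i$-node.}
\end{equation}
In the linear case the functors are the summands of Harish-Chandra restriction and induction from \cite[Section 7.3]{CR-sl2}. They preserve lattices with unipotent characters, so they preserve $\C$, and \eqref{eq:branch} follows from \cite[Section 4.2]{BDK}. In the symmetric case the action on $\C$ is that of \cite{hong-yacobi}, with residues relabelled to match our labelling of Weyl modules, and it descends to the Serre quotient $\mathcal{U}$.

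\subsection{Families}\label{subsec:families}

Fix $i\in\Z/e$. Following \cite{losev}, two partitions lie in the same \emph{$i$-family} if they differ only in $i$-nodes. A family has a smallest member, and its members correspond to the subsets of the set of addable $i$-nodes of that partition. In these terms, $s_i$ takes a subset to its complement.

Let $c(\lambda)$ be the sum of the contents of those nodes of $\lambda$ which are not $i$-nodes. This is constant on families.

\begin{lem}\label{lem:families}
Let $\mu$ be obtained from $\lambda$ by a move. Then either $c(\mu)>c(\lambda)$, or the move replaces an $i$-node by an $i$-node of larger content. In the second case, for any $y$, the number $h_y(\mu)-h_y(\lambda)$ is a positive multiple of $y(i)-y(i-1)$.
\end{lem}

\begin{proof}
The move adds the contents $a+1,\ldots,a+t$ and removes the contents $b-t+1,\ldots,b$. These two lists have the same residues, with multiplicity, because $e\mid t$ or $a\equiv b-t$. Every entry of the first list exceeds every entry of the second. Hence $c(\mu)>c(\lambda)$ unless all the residues are $i$, that is, unless $t=1$ and $a+1\equiv b\equiv i$. In that case $w_i$ increases by $(a+1-b)/e$, and $w_{i-1}$ decreases by the same amount.
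\end{proof}

Conversely, any replacement of a removable $i$-node by an addable $i$-node of larger content is a move.

Choose a total order $\preceq$ on the $i$-families such that $\phi\prec\psi$ whenever $c(\phi)>c(\psi)$. By Lemma \ref{lem:families}, the union of the families $\preceq\phi$ is an ideal, as is the union of the families $\prec\phi$. Let $\C_{\preceq\phi}$ and $\C_{\prec\phi}$ be the corresponding Serre subcategories. They are stable under $E_i$ and $F_i$, by \eqref{eq:branch} and exactness. So
\[
\C_\phi=\C_{\preceq\phi}/\C_{\prec\phi}
\]
is a highest weight category with poset $\phi$, and it inherits an $\mathfrak{sl}_2$-categorification satisfying \eqref{eq:branch}. A sequence of moves between two members of $\phi$ never leaves $\phi$, so the order on $\phi$ is generated by moves of the second kind in Lemma \ref{lem:families}.

\subsection{Rickard complexes}

For any $\mathfrak{sl}_2$-categorification, the Rickard complex $\Theta$ is a complex of exact functors which gives derived equivalences between opposite weight spaces \cite[Theorem 6.4]{CR-sl2}. In our notation, on the weight space where $a_i-r_i=n$, it has the term $F^{(n+t)}E^{(t)}$ in homological degree $t$, and its differentials come from a counit.

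The key input is Losev's theorem that, for a basic categorification, the Rickard complex realises Ringel duality.

\begin{thm}[{\cite[Section 7]{losev}}]\label{thm:losev}
Let $\mathcal{H}$ be a highest weight category whose poset consists of the subsets of $\{1,\ldots,m\}$, where subsets of the same size are compared in the dominance order. Suppose that $\mathcal{H}$ has an $\mathfrak{sl}_2$-categorification such that $F\Delta(S)$ and $E\Delta(S)$ are filtered by the $\Delta(S')$, once each, with $S'$ obtained from $S$ by respectively adding and removing one element. Then
\[
\Theta\nabla(S)\cong\Delta(S^c)[\,|S|\,],
\]
where $S^c$ is the complement of $S$. Equivalently, $\Theta^{-1}\Delta(S)\cong\nabla(S^c)[-|S^c|]$.
\end{thm}

Let $\Theta_i$ be the Rickard complex for $E_i$ and $F_i$. Both $\Theta_i$ and $\Theta_i^{-1}$ give equivalences $D^b(\C_{\tau,w})\iso D^b(\C_{s_i\tau,w})$. They also give standard equivalences $D^b(B_{\tau,w})\iso D^b(B_{s_i\tau,w})$, and they commute with $f$. Each is a complex of summands of composites of $E_i$ and $F_i$. Hence they preserve $D^b(\C_{\preceq\phi})$ and commute with the quotient functor to $D^b(\C_\phi)$. Theorem \ref{thm:losev} applies to $\C_\phi$, so for $\lambda\in\phi$ we have
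\begin{equation}\label{eq:losev}
\Theta_i\nabla(\lambda)\cong\Delta(s_i\lambda)[r_i(\lambda)],\qquad
\Theta_i^{-1}\Delta(\lambda)\cong\nabla(s_i\lambda)[-a_i(\lambda)]
\qquad\text{in }D^b(\C_\phi).
\end{equation}

\section{Exceptional Collections and Perverse Equivalences}\label{sec:main}

\subsection{The main theorem}

Most of this section is devoted to the following result.

\begin{thm}\label{thm:main}
Let $q$ have order $e\ge2$ modulo $\ell$, and let $B_{\tau,w}$ be a unipotent block of $k\GL_n(q)$ with $w<\ell$ and with Brauer correspondent $b$. Let $y:\Z/e\to\{0,\ldots,e-1\}$ be a bijection. Then there is an indexing of the simple $b$-modules by $\Lambda_{\tau,w}$ and a standard derived equivalence
\[
D^b(B_{\tau,w})\iso D^b(b)
\]
which is perverse relative to $(\le,\pi_y)$. In particular, it is perverse relative to the reverse dominance order.
\end{thm}

After some general lemmas, we show in Proposition \ref{prop:reflection} how to pass from $\tau$ to $s_i\tau$. The induction starts at a Rouquier block, in Proposition \ref{prop:base}.

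\subsection{Exceptional collections}

Let $\mathcal{D}$ be a $k$-linear triangulated category in which every $\Hom^*(X,Y)$ is finite-dimensional. Let $\Lambda$ be a finite set, and let $h:\Lambda\to\Z$.

\begin{defn}
A collection $(Y_\lambda)_{\lambda\in\Lambda}$ in $\mathcal{D}$ is \emph{$h$-exceptional} if $\Hom^*(Y_\lambda,Y_\lambda)=k$ for all $\lambda$, and $\Hom^*(Y_\lambda,Y_\mu)=0$ whenever $\lambda\ne\mu$ and $h(\lambda)\ge h(\mu)$.
\end{defn}

This property is unaffected by shifting the individual objects.

\begin{lem}\label{lem:quotient}
Let $(Y_\lambda)$ be $h$-exceptional and let $I$ be any subset of $\Lambda$. Then the images of the $Y_\lambda$ with $\lambda\notin I$ are $h$-exceptional in $\mathcal{D}/\langle Y_\kappa:\kappa\in I\rangle$.
\end{lem}

\begin{proof}
By induction we may take $I=\{\kappa\}$. Put $Z=Y_\kappa$. For $Y\in\mathcal{D}$, let $Y'$ be the cone of the evaluation map $\Hom^*(Z,Y)\otimes Z\to Y$. Then $\Hom^*(Z,Y')=0$, so the graded space of morphisms from $X$ to $Y$ in the quotient is $\Hom^*(X,Y')$. This is finite-dimensional, and it agrees with $\Hom^*(X,Y)$ unless both $\Hom^*(X,Z)$ and $\Hom^*(Z,Y)$ are non-zero. For $X=Y_\lambda$ and $Y=Y_\mu$, that exception forces $h(\lambda)<h(\kappa)<h(\mu)$, and the definition imposes no condition on such a pair.
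\end{proof}

Now let $\mathcal{H}$ be a highest weight category with poset $(\Lambda,\le)$, and let $(Y_\lambda)$ be a triangular $h$-exceptional collection in $D^b(\mathcal{H})$. We stress that no relation between $h$ and $\le$ is assumed. If $I\subset J$ are ideals, then by Lemmas \ref{lem:criterion}(i) and \ref{lem:quotient},
\begin{equation}\label{eq:layer}
\text{the images of the $Y_\lambda$, $\lambda\in J\setminus I$, are triangular and $h$-exceptional in $D^b(\mathcal{H}_J/\mathcal{H}_I)$.}
\end{equation}
When $h$ is monotone, the collection is determined.

\begin{lem}\label{lem:rigid}
Let $(Y_\lambda)$ be triangular and $h$-exceptional in $D^b(\mathcal{H})$. If $h$ is strictly increasing on $(\Lambda,\le)$, then $Y_\lambda\cong\Delta(\lambda)$ for all $\lambda$. If $h$ is strictly decreasing, then $Y_\lambda\cong\nabla(\lambda)$ for all $\lambda$.
\end{lem}

\begin{proof}
Let $I=\{\mu:\mu<\lambda\}$. If $h$ is strictly increasing, then $\Hom^*(Y_\lambda,Y_\mu)=0$ for $\mu\in I$. By Lemma \ref{lem:criterion}(i), $Y_\lambda$ lies in the left orthogonal of $D_I(\mathcal{H})$. So does $\Delta(\lambda)$. The quotient functor by $D_I(\mathcal{H})$ is fully faithful on this orthogonal, and sends both objects to $L(\lambda)$. Hence they are isomorphic. The second statement follows in the same way from the right orthogonal.
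\end{proof}

The next lemma will allow us to change the residue $i$ from one step of the induction to the next.

\begin{lem}\label{lem:refine}
If an $h$-exceptional collection in $D^b(\mathcal{H})$ is triangular for one total order refining $\le$, then it is triangular for $\le$.
\end{lem}

\begin{proof}
Any two total orders refining $\le$ are connected by a sequence of exchanges of adjacent elements which are incomparable for $\le$. Moreover, $\le$ is the intersection of these total orders. It therefore suffices to show that triangularity survives one such exchange.

Let $\mu$ immediately precede $\lambda$, with $\mu$ and $\lambda$ incomparable. We must show that $L(\mu)$ does not occur in the homology of $Y_\lambda$. Let $I$ be the set of elements preceding $\mu$, and let $J=I\cup\{\mu,\lambda\}$. The poset of $\mathcal{H}_J/\mathcal{H}_I$ consists of two incomparable elements, so this category is semisimple. By \eqref{eq:layer}, applied with the total order, the image of $Y_\lambda$ in its derived category has endomorphism ring $k$. So this image is a shift of a simple object. It involves $L(\lambda)$, and hence does not involve $L(\mu)$.
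\end{proof}

\subsection{Reflections}

We return to the categories of Section \ref{sec:fock}, in either case. The following proposition is the heart of the argument. It holds for every weight $w$.

\begin{prop}\label{prop:reflection}
Let $y:\Z/e\to\Z$ be injective, and let $(Y_\lambda)$ be a triangular $h_y$-exceptional collection in $D^b(\C_{\tau,w})$. For $i\in\Z/e$, set
\[
\Xi_{i,y}=\begin{cases}\Theta_i^{-1}&\text{if }y(i-1)>y(i),\\ \Theta_i&\text{if }y(i-1)<y(i).\end{cases}
\]
Then the objects
\[
\overline{Y}_{s_i\lambda}=\Xi_{i,y}(Y_\lambda)[\varepsilon_{i,y}(\lambda)]
\]
form a triangular $h_{ys_i}$-exceptional collection in $D^b(\C_{s_i\tau,w})$.
\end{prop}

\begin{proof}
The new collection is $h_{ys_i}$-exceptional, because $\Xi_{i,y}$ is an equivalence and $h_{ys_i}(s_i\lambda)=h_y(\lambda)$.

Let $\phi$ be an $i$-family meeting $\Lambda_{\tau,w}$. For $\lambda\in\phi\cap\Lambda_{\tau,w}$, the object $Y_\lambda$ lies in $D^b(\C_{\preceq\phi})$, and therefore so does $\overline{Y}_{s_i\lambda}$. Let $Q$ be the quotient functor from this category to $D^b(\C_\phi)$. By \eqref{eq:layer}, the objects $QY_\lambda$ form a triangular $h_y$-exceptional collection for the summand of $\C_\phi$ with poset $\phi\cap\Lambda_{\tau,w}$.

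Suppose that $y(i-1)>y(i)$. By Lemma \ref{lem:families}, $h_y$ is strictly increasing on $\phi$. Lemma \ref{lem:rigid} gives $QY_\lambda\cong\Delta(\lambda)$, and then \eqref{eq:losev} gives
\[
Q\overline{Y}_{s_i\lambda}\cong\Theta_i^{-1}\Delta(\lambda)[a_i(\lambda)]\cong\nabla(s_i\lambda).
\]
If instead $y(i-1)<y(i)$, then $h_y$ is strictly decreasing on $\phi$. So $QY_\lambda\cong\nabla(\lambda)$, and
\[
Q\overline{Y}_{s_i\lambda}\cong\Theta_i\nabla(\lambda)[-r_i(\lambda)]\cong\Delta(s_i\lambda).
\]

In both cases $L(s_i\lambda)$ occurs once in the homology of $\overline{Y}_{s_i\lambda}$, in degree $0$. Every other composition factor $L(\mu)$ has either $\mu\in\phi$ and $\mu<s_i\lambda$, or $\mu$ in a family $\prec\phi$. Order $\Lambda_{s_i\tau,w}$ first by families, and then within each family by a total order refining $\le$. We have shown that the new collection is triangular for this total order, which refines $\le$ by Lemma \ref{lem:families}. Lemma \ref{lem:refine} completes the proof.
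\end{proof}

\subsection{Rouquier blocks}\label{subsec:rouquier}

From now on, $w<\ell$. Let $\rho$ be the Rouquier core for $w$. The numbers $g_j(\rho)$, taken in increasing order, have consecutive differences $(w-1)e+1$. Let $y_0(j)$ be the number of runners of $\rho$ longer than runner $j$. By Lemma \ref{lem:far}(i), no hook of a partition in $\Lambda_{\rho,w}$ has its bead on a shorter runner than its gap. In particular,
\begin{equation}\label{eq:pibase}
\pi_{y_0}=h_{y_0}\quad\text{on }\Lambda_{\rho,w}.
\end{equation}

\begin{lem}\label{lem:baseexc}
The function $h_{y_0}$ is strictly increasing on $(\Lambda_{\rho,w},\le)$. Hence the standard objects form a triangular $h_{y_0}$-exceptional collection in $D^b(\C_{\rho,w})$.
\end{lem}

\begin{proof}
Let $\mu$ be obtained from $\lambda\in\Lambda_{\rho,w}$ by a move, with $a,b,t$ as in Definition \ref{defn:move}. Suppose that $e$ divides both $t$ and $a-b+t$. Then $t/e$ and $(a-b+t)/e$ are hook lengths in a component of the $e$-quotient of $\lambda$, so they are at most $w<\ell$. This gives $\nu(t)=1=\nu(a-b+t)$, a contradiction.

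So $e$ divides exactly one of the two numbers, and $a$ and $b$ lie on different runners. The move raises one of these beads along its runner $j$ to $a+t$, and lowers the other along its runner $j'$ to $b-t$. Thus $w_j$ increases and $w_{j'}$ decreases by the same positive amount. The partition $\mu$ has a hook with bead $a+t$ on runner $j$ and gap $a$ or $b$ on runner $j'$. Hence $j$ is the longer runner, so $y_0(j)<y_0(j')$ and $h_{y_0}(\mu)<h_{y_0}(\lambda)$. The second statement follows from Section \ref{subsec:hw}.
\end{proof}

Let $\tilde A$ be the principal block of $\OO G_e$, and let $A=k\otimes_\OO\tilde A$. Write $\chi_t$ for the character labelled by $(e-t,1^t)$. The Brauer tree of $A$ is a line with $d$ edges. Its vertices are $\chi_0,\ldots,\chi_{d-1}$, in this order, followed by an exceptional vertex of multiplicity $m=(|C|-1)/d$; see \cite{FS-trees} for the linear case. In the symmetric case $m=1$, and we regard $\chi_{e-1}$ as the exceptional vertex.

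For $0\le t<d$, let $L_t$ be the simple module on the edge following $\chi_t$, let $P_t$ be its projective cover, and put $\Delta_t=f\Delta(e-t,1^t)$. Then $\Delta_0=L_0$, and for $t>0$ the module $\Delta_t$ has length two, with head $L_t$ and socle $L_{t-1}$.

The following is due to Chuang and Kessar \cite{chuang-kessar} in the symmetric case, and to Turner \cite{turner} and Miyachi \cite{miyachi} in the linear case.

\begin{thm}\label{thm:rock}
The block over $\OO$ with core $\rho$ and weight $w<\ell$ is Morita equivalent to $\tilde A\wr\Sym_w$. Under this equivalence, $\chi_\lambda$ corresponds to an irreducible character lying over the character $\bigotimes_j\chi_{y_0(j)}^{\otimes w_j(\lambda)}$ of $\tilde A^{\otimes w}$.
\end{thm}

Let $M=(M_0,\ldots,M_{d-1})$ be a list of modules over an algebra $R$, and let $\bm\mu=(\mu^0,\ldots,\mu^{d-1})$ be a multipartition of $w$, with $n_t=|\mu^t|$. Write $V^{\mu^t}$ for the simple $k\Sym_{n_t}$-module labelled by $\mu^t$, and set
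\[
M(\bm\mu)=\operatorname{Ind}_{\bigotimes_tR\wr\Sym_{n_t}}^{R\wr\Sym_w}\ \bigotimes_t\big(M_t^{\otimes n_t}\otimes V^{\mu^t}\big).
\]
Since $w!$ is invertible in $k$, this construction applied to the simple $R$-modules gives the simple $R\wr\Sym_w$-modules.

A standard derived equivalence between symmetric algebras $R$ and $R'$ induces one between $R\wr\Sym_w$ and $R'\wr\Sym_w$, by taking the $w$th tensor power of a two-sided tilting complex \cite{marcus}. If the first sends each $M_t$ to a shifted module $M'_t[c_t]$, then the second sends
\begin{equation}\label{eq:wreath}
M(\bm\mu)\longmapsto M'(\bm\mu^*)\Big[\sum_tc_tn_t\Big].
\end{equation}
Here $\bm\mu^*$ is obtained by conjugating those $\mu^t$ for which $c_t$ is odd, on account of the Koszul sign rule.

For a bijection $y:\Z/e\to\{0,\ldots,e-1\}$, put
\[
\Lambda^y_{\tau,w}=\{\lambda\in\Lambda_{\tau,w}: w_j(\lambda)=0\text{ whenever }y(j)\ge d\}.
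\]
In the linear case this is the whole of $\Lambda_{\tau,w}$.

\begin{prop}\label{prop:base}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Under Theorem \ref{thm:rock}, the modules $f\Delta(\lambda)$ with $\lambda\in\Lambda^{y_0}_{\rho,w}$ correspond bijectively to the modules $\Delta(\bm\mu)$ formed from $(\Delta_0,\ldots,\Delta_{d-1})$. If $\lambda$ corresponds to $\bm\mu$, then $w_j(\lambda)=n_{y_0(j)}$ whenever $y_0(j)<d$.
\item There is an indexing $(T_\lambda)$ of the simple $N_w$-modules by $\Lambda^{y_0}_{\rho,w}$, and a standard equivalence $D^b(N_w)\iso D^b(B_{\rho,w})$ sending $T_\lambda$ to $f\Delta(\lambda)[-\pi_{y_0}(\lambda)]$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The $\Delta(\bm\mu)$ lift to lattices. Their characters are all the irreducible characters lying over products of $\chi_0,\ldots,\chi_{d-1}$, so they correspond to the $\chi_\lambda$ with $\lambda\in\Lambda^{y_0}_{\rho,w}$. The head of $\Delta(\bm\mu)$ is the simple module $L(\bm\mu)$, and its other composition factors have a smaller value of $\sum_ttn_t$. Thus these rows of the decomposition matrix form a square matrix which is unitriangular, with the heads on the diagonal.

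The same matrix is unitriangular with the modules $fL(\lambda)$ on the diagonal. (In the symmetric case these are non-zero by Lemma \ref{lem:far}(ii).) A unitriangular matrix admits only one bijection from rows to columns along non-zero entries. So $fL(\lambda)$ corresponds to $L(\bm\mu)$. Now $f\Delta(\lambda)$ and the module corresponding to $\Delta(\bm\mu)$ both lift to lattices which have character $\chi_\lambda$ and are quotients of the projective cover of $fL(\lambda)$ over $\OO$. There is only one such quotient, because $\chi_\lambda$ occurs once in that projective.

(ii) For $0\le s<d$, let $X_s$ be the complex $P_s\to P_{s+1}\to\cdots\to P_{d-1}$ with non-zero differentials and with $P_t$ in degree $-t$. By \cite[Theorem 4.2]{rickard}, in its dual form, $\bigoplus_sX_s$ is a tilting complex whose endomorphism algebra is that of the star with $d$ edges and central multiplicity $m$. This algebra is $N_1$.

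The space $\Hom(P_u,\Delta_t)$ is one-dimensional for $u\in\{t-1,t\}$ and is zero otherwise. For $t>0$, the differential induces an isomorphism $\Hom(P_t,\Delta_t)\to\Hom(P_{t-1},\Delta_t)$. Therefore $\Hom^*(X_s,\Delta_t[-t])$ is $k$, in degree $0$, if $s=t$, and is zero otherwise. So there is a standard equivalence $D^b(N_1)\iso D^b(A)$ sending the simple modules to the $\Delta_t[-t]$. By \eqref{eq:wreath}, its wreath product sends the simple $N_w$-modules to the objects $\Delta(\bm\mu)[-\sum_ttn_t]$. Now apply (i) and \eqref{eq:pibase}.
\end{proof}

\subsection{Proof of the main theorem}

We first record what the induction gives in both cases.

\begin{prop}\label{prop:transport}
Let $\tau$ be an $e$-core, let $w<\ell$, and let $y:\Z/e\to\{0,\ldots,e-1\}$ be a bijection. There exist a triangular $h_y$-exceptional collection $(Y_\lambda)$ in $D^b(\C_{\tau,w})$, an indexing $(T_\lambda)$ of the simple $N_w$-modules by $\Lambda^y_{\tau,w}$, and a standard equivalence $\Phi:D^b(N_w)\iso D^b(B_{\tau,w})$ such that
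\[
\Phi(T_\lambda)\cong fY_\lambda[-\pi_y(\lambda)]\qquad\text{for all }\lambda\in\Lambda^y_{\tau,w}.
\]
\end{prop}

\begin{proof}
The statement holds for $(\rho,y_0)$, by Lemma \ref{lem:baseexc} and Proposition \ref{prop:base}.

Suppose that it holds for $(\tau,y)$, and let $(\overline{Y}_\mu)$ be the collection given by Proposition \ref{prop:reflection}. Since $\Xi_{i,y}$ commutes with $f$, equation \eqref{eq:pi} gives
\[
\Xi_{i,y}\Phi(T_\lambda)\cong f\overline{Y}_{s_i\lambda}[-\varepsilon_{i,y}(\lambda)-\pi_y(\lambda)]=f\overline{Y}_{s_i\lambda}[-\pi_{ys_i}(s_i\lambda)].
\]
Also $s_i$ maps $\Lambda^y_{\tau,w}$ onto $\Lambda^{ys_i}_{s_i\tau,w}$. Hence the statement holds for $(s_i\tau,ys_i)$.

The group generated by the $s_i$ acts transitively on $e$-cores. The elements $s_1,\ldots,s_{e-1}$ fix the empty core and generate all permutations of the runners. So every pair $(\tau,y)$ is reached from $(\rho,y_0)$.
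\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In the linear case $\Lambda^y_{\tau,w}=\Lambda_{\tau,w}$, and $f$ is exact and bijective on simple objects. So the collection $(fY_\lambda)$ of Proposition \ref{prop:transport} is triangular in $D^b(B_{\tau,w})$. The simple modules $T_\lambda$ are trivially triangular in $D^b(N_w)$, and $\Phi^{-1}(fY_\lambda)\cong T_\lambda[\pi_y(\lambda)]$. By Lemma \ref{lem:criterion}, $\Phi^{-1}$ is perverse relative to $(\le,\pi_y)$. Finally, $N_w$ is Morita equivalent to $b$.
\end{proof}

The passage to arbitrary blocks is the usual one, as in \cite[Section 7.3]{CR-sl2}.

\begin{cor}\label{cor:allblocks}
If $\ell\nmid q$, then every block of $k\GL_n(q)$ with abelian defect groups is perversely equivalent to its Brauer correspondent.
\end{cor}

\begin{proof}
By \cite{BR}, the block is Morita equivalent to a unipotent block of a product of groups $\GL_{n_t}(q^{d_t})$. The two blocks have isomorphic defect groups and Morita equivalent Brauer correspondents \cite{BDR}, \cite{ruhstorfer}. So we may work with a tensor product of unipotent blocks with abelian defect groups.

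If $\ell$ divides $q^{d_t}-1$, then $n_t<\ell$, and that factor is Morita equivalent to its Brauer correspondent by \cite{puig}. For each other factor of positive weight we use Proposition \ref{prop:transport}. In every case there is a standard equivalence sending the simple modules of the Brauer correspondent to shifts of the members of a triangular collection. By the K\"{u}nneth formula, the tensor product of these equivalences has the same property for the product order. It is perverse by Lemma \ref{lem:criterion}.
\end{proof}

For example, take $e=2$, with $y(0)=1$ and $y(1)=0$. Then $\pi_y(\lambda)$ counts the hooks with an even bead, so it is the sum of the parts $\lambda_t$ with $\lambda_t\equiv t\pmod 2$. For the principal block of $\GL_4(q)$ we obtain
\begin{equation}\label{eq:gl4}
\begin{array}{c|ccccc}
\lambda&(4)&(3,1)&(2^2)&(2,1^2)&(1^4)\\ \hline
\pi_y(\lambda)&0&3&2&1&2
\end{array}
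\end{equation}
In particular, the perversity function need not be monotone along the filtration.

\subsection{Self-perverse equivalences}

We remain in the linear case, and omit the inclusion $f$ from the notation. For $j\in\Z/e$, let
\[
\sigma_j(\lambda)=\sum_{t\,:\,\lambda_t-t\equiv j}\lambda_t
\]
be the number of hooks of $\lambda$ whose bead is on runner $j$. The argument for \eqref{eq:pi} shows that
\begin{equation}\label{eq:sigma}
\sigma_{s_i(j)}(s_i\lambda)-\sigma_j(\lambda)=
\begin{cases}a_i(\lambda)&\text{if }j=i-1,\\ -r_i(\lambda)&\text{if }j=i,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

\begin{thm}\label{thm:self}
Let $B_{\tau,w}$ be as in Theorem \ref{thm:main}. For every $j\in\Z/e$ there is a standard autoequivalence of $D^b(B_{\tau,w})$ which is self-perverse relative to $(\le,2\sigma_j)$.
\end{thm}

\begin{proof}
Call the pair $(\tau,j)$ \emph{good} if there exist the following.
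\begin{itemize}
\item Injective functions $y,y':\Z/e\to\Z$ which agree away from $j$, such that $y$ takes its maximum at $j$ and $y'$ takes its minimum at $j$.
\item Triangular collections $(Y_\lambda)$ and $(Y'_\lambda)$ in $D^b(\C_{\tau,w})$ which are $h_y$-exceptional and $h_{y'}$-exceptional respectively.
\item A standard autoequivalence $\Psi$ of $D^b(B_{\tau,w})$ with $\Psi(Y_\lambda)\cong Y'_\lambda[2\sigma_j(\lambda)]$ for all $\lambda$.
\end{itemize}
By Lemma \ref{lem:criterion}, it suffices to show that every pair is good.

Suppose that $(\tau,j)$ is good, and apply Proposition \ref{prop:reflection} to both collections. The autoequivalence $\Xi_{i,y'}\Psi\,\Xi_{i,y}^{-1}$ sends
\[
\overline{Y}_{s_i\lambda}\longmapsto\overline{Y'}_{s_i\lambda}\big[2\sigma_j(\lambda)+\varepsilon_{i,y}(\lambda)-\varepsilon_{i,y'}(\lambda)\big].
\]
The difference $\varepsilon_{i,y}-\varepsilon_{i,y'}$ is $a_i+r_i$ if $j=i-1$, is $-a_i-r_i$ if $j=i$, and is zero otherwise. Since $a_i-r_i$ is constant on $\Lambda_{\tau,w}$, equation \eqref{eq:sigma} shows that the shift is $2\sigma_{s_i(j)}(s_i\lambda)$ up to a constant. Hence $(s_i\tau,s_i(j))$ is good. By transitivity, as in Proposition \ref{prop:transport}, it remains to find one good pair.

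We take $(\rho,j)$ with $j$ the shortest runner, so that $y_0(j)=e-1$. By Lemma \ref{lem:far}(i), $\sigma_j=w_j$ on $\Lambda_{\rho,w}$. Let $y=y_0$ and $Y_\lambda=\Delta(\lambda)$, and define $y'$ by changing the value at $j$ to $-1$.

Consider first the algebra $A$, and put $P=P_{e-1}$. Then $\End_A(P)=k[z]/(z^{m+1})$, where the image of $z$ is the kernel of $P\to\Delta_{e-1}$. The kernel of $z$ is the module $\nabla_{e-1}=\nabla(1^e)$, of length two, with socle $L_{e-1}$ and head $L_{e-2}$. The algebra $\End_A(P)$ is periodic of period $2$, so Grant's periodic twist at $P$ \cite{grant} is a standard autoequivalence of $D^b(A)$. It sends a module $M$ to the complex
\[
P\otimes_k\Hom(P,M)\xrightarrow{\ z\otimes1-1\otimes z\ }P\otimes_k\Hom(P,M)\longrightarrow M
\]
in degrees $2$, $1$ and $0$. It therefore fixes $\Delta_t$ for $t<e-1$, and sends $\Delta_{e-1}$ to $\nabla_{e-1}[2]$.

Put $Z=(\Delta_0,\ldots,\Delta_{e-2},\nabla_{e-1})$. If $\lambda$ corresponds to $\bm\mu$ in Proposition \ref{prop:base}(i), let $Y'_\lambda$ be the module corresponding to $Z(\bm\mu)$. By \eqref{eq:wreath}, the wreath product of the periodic twist gives an autoequivalence $\Psi$ of $D^b(B_{\rho,w})$ with $\Psi(Y_\lambda)\cong Y'_\lambda[2w_j(\lambda)]$. The modules $Y'_\lambda$ and $\Delta(\lambda)$ have the same composition factors, so $(Y'_\lambda)$ is triangular.

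It remains to show that $(Y'_\lambda)$ is an $h_{y'}$-exceptional collection in $D^b(\C_{\rho,w})$. Let $S=k\otimes_\OO(\tilde Au_e)$, so that $S\modcat=\C_{\emptyset,1}$. The Morita equivalence of Theorem \ref{thm:rock} matches the unipotent characters with the characters of $(\tilde Au_e)\wr\Sym_w$. It therefore restricts to an equivalence between $\C_{\rho,w}$ and $(S\wr\Sym_w)\modcat$, and the $Y'_\lambda$ lie in $\C_{\rho,w}$.

Put $v(t)=t$ for $t<e-1$ and $v(e-1)=-1$, so that $h_{y'}(\lambda)=\sum_tv(t)n_t$. By Section \ref{subsec:hw}, the list $Z$ is $v$-exceptional in $D^b(S)$. Since $w!$ is invertible, $\Hom^*(Z(\bm\mu),Z(\bm\nu))$ over $S\wr\Sym_w$ is the space of $\Sym_w$-invariants of the same space computed over $S^{\otimes w}$. By the K\"{u}nneth formula,
\[
\Hom^*(Z_{t_1}\otimes\cdots\otimes Z_{t_w},\,Z_{t'_1}\otimes\cdots\otimes Z_{t'_w})
\]
vanishes unless $v(t_s)\le v(t'_s)$ for all $s$. If $\sum_sv(t_s)\ge\sum_sv(t'_s)$, it therefore vanishes unless the two sequences coincide, and then it is $k$.

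Now suppose that $h_{y'}$ is at least as large at $\bm\mu$ as at $\bm\nu$. Then $\Hom^*(Z(\bm\mu),Z(\bm\nu))$ vanishes unless $|\mu^t|=|\nu^t|$ for all $t$. In that case it equals $\bigotimes_t\Hom_{\Sym_{n_t}}(V^{\mu^t},V^{\nu^t})$, which is $k$ if $\bm\mu=\bm\nu$ and is zero otherwise. So $(\rho,j)$ is good.
\end{proof}

Perversity functions add under composition when the filtration is fixed \cite{CR-perverse}. Hence every integral combination of the functions $2\sigma_j$ is the perversity function of a self-perverse equivalence of $B_{\tau,w}$.

\section{Application to the Symmetric Groups}\label{sec:symm}

Let $p=\ell$ be odd, and consider the symmetric case. Proposition \ref{prop:transport} still holds, but the Schur functor kills the simple objects labelled by $p$-singular partitions. We obtain a perverse equivalence when the set $\Lambda^y_{\tau,w}$ consists of $p$-regular partitions.

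\subsection{Blocks with a distant runner}

\begin{thm}\label{thm:symm}
Let $\tau$ be a $p$-core, and let $\gamma_0<\cdots<\gamma_{p-1}$ be the numbers $g_j(\tau)$ in increasing order. Let $w<p$, and suppose that
\[
\gamma_1-\gamma_0>(w-1)p\qquad\text{or}\qquad\gamma_{p-1}-\gamma_{p-2}>(w-1)p.
\]
Then the block $B_{\tau,w}$ of $k\Sym_n$ is perversely equivalent to its Brauer correspondent. In the first case, let $y:\Z/p\to\{0,\ldots,p-1\}$ be any bijection taking the value $p-1$ on the shortest runner. Then the equivalence may be chosen to be perverse relative to the reverse dominance order on $p$-regular partitions, with perversity function $\pi_y$.
\end{thm}

\begin{proof}
Tensoring with the sign representation conjugates the core and exchanges the two conditions, so we may assume the first. Apply Proposition \ref{prop:transport} with the given $y$. By Lemma \ref{lem:far}(ii), every partition in $\Lambda^y_{\tau,w}$ is $p$-regular. Derived equivalent algebras have the same number of simple modules, so $\Lambda^y_{\tau,w}$ is the set of all $p$-regular partitions in the block.

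The functor $f$ is exact. It sends the $L(\lambda)$ with $\lambda$ $p$-regular to the simple modules of the block, and the other $L(\lambda)$ to zero. Hence the $fY_\lambda$ with $\lambda\in\Lambda^y_{\tau,w}$ form a triangular collection in $D^b(B_{\tau,w})$. By Lemma \ref{lem:criterion}, $\Phi^{-1}$ is perverse with perversity function $\pi_y$.
\end{proof}

For a Rouquier block, all $p-1$ differences $\gamma_{t+1}-\gamma_t$ exceed $(w-1)p$. Theorem \ref{thm:symm} asks this of only one of them, and places no condition on the relative positions of the other $p-1$ runners.

\subsection{A block of $\Sym_8$ in characteristic 3}

Take $p=3$, $w=2$ and $\tau=(1^2)$. This block is the twist by the sign representation of the principal block of $\Sym_8$, which is studied in \cite{craven-rouquier} and \cite{dabson}. We have $g_0(\tau)=3$, $g_1(\tau)=-2$ and $g_2(\tau)=2$, so Theorem \ref{thm:symm} applies. With $y(0)=0$, $y(1)=2$ and $y(2)=1$, we find
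\[
\begin{array}{c|ccccc}
\lambda&(7,1)&(6,2)&(4^2)&(4,2^2)&(3,2^2,1)\\ \hline
\pi_y(\lambda)&0&3&2&1&2
\end{array}
\]
The block is Morita equivalent to the principal $3$-block of $\mathfrak{A}_8\cong\GL_4(2)$. These values, computed on three runners, agree with those computed on two runners in \eqref{eq:gl4}.

For a general block of a symmetric group, the $p$-regular partitions need not be described by the vanishing of one component of the $p$-quotient, and our argument does not apply. We do not know whether every block of a symmetric group with abelian defect groups is perversely equivalent to its Brauer correspondent.

\begin{thebibliography}{99}

\bibitem{bezrukavnikov} R.~Bezrukavnikov, \emph{Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone}, Represent. Theory 7 (2003), 1--18.

\bibitem{BDR} C.~Bonnaf\'{e}, J.-F.~Dat and R.~Rouquier, \emph{Derived categories and Deligne--Lusztig varieties II}, Ann. of Math. 185 (2017), 609--670.

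\bibitem{BR} C.~Bonnaf\'{e} and R.~Rouquier, \emph{Cat\'{e}gories d\'{e}riv\'{e}es et vari\'{e}t\'{e}s de Deligne--Lusztig}, Publ. Math. IH\'{E}S 97 (2003), 1--59.

\bibitem{broue} M.~Brou\'{e}, \emph{Isom\'{e}tries parfaites, types de blocs, cat\'{e}gories d\'{e}riv\'{e}es}, Ast\'{e}risque 181--182 (1990), 61--92.

\bibitem{BDK} J.~Brundan, R.~Dipper and A.~Kleshchev, \emph{Quantum linear groups and representations of $\GL_n(\mathbb{F}_q)$}, Mem. Amer. Math. Soc. 149 (2001), no.~706.

\bibitem{chuang-kessar} J.~Chuang and R.~Kessar, \emph{Symmetric groups, wreath products, Morita equivalences, and Brou\'{e}'s abelian defect group conjecture}, Bull. London Math. Soc. 34 (2002), 174--184.

\bibitem{CR-sl2} J.~Chuang and R.~Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. 167 (2008), 245--298.

\bibitem{CR-perverse} J.~Chuang and R.~Rouquier, \emph{Perverse equivalences}, preprint, 2017.

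\bibitem{CPS} E.~Cline, B.~Parshall and L.~Scott, \emph{Finite dimensional algebras and highest weight categories}, J. Reine Angew. Math. 391 (1988), 85--99.

\bibitem{craven-DL} D.~A.~Craven, \emph{On the cohomology of Deligne--Lusztig varieties}, arXiv:1107.1871.

\bibitem{craven-cyclic} D.~A.~Craven, \emph{Perverse equivalences and Brou\'{e}'s conjecture II: the cyclic case}, arXiv:1207.0116.

\bibitem{craven-rouquier} D.~A.~Craven and R.~Rouquier, \emph{Perverse equivalences and Brou\'{e}'s conjecture}, Adv. Math. 248 (2013), 1--58.

\bibitem{dabson} A.~Dabson, \emph{Strongly periodic modules and perverse autoequivalences}, arXiv:2501.07990.

\bibitem{FS-blocks} P.~Fong and B.~Srinivasan, \emph{The blocks of finite general linear and unitary groups}, Invent. Math. 69 (1982), 109--153.

\bibitem{FS-trees} P.~Fong and B.~Srinivasan, \emph{Brauer trees in $\GL(n,q)$}, Math. Z. 187 (1984), 81--88.

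\bibitem{grant} J.~Grant, \emph{Derived autoequivalences from periodic algebras}, Proc. London Math. Soc. 106 (2013), 375--409.

\bibitem{HLLY} I.~Halacheva, A.~Licata, I.~Losev and O.~Yacobi, \emph{Categorical braid group actions and cactus groups}, Adv. Math. 429 (2023); arXiv:2101.05931.

\bibitem{hong-yacobi} J.~Hong and O.~Yacobi, \emph{Polynomial functors and categorifications of Fock space II}, Adv. Math. 237 (2013), 360--403.

\bibitem{irving} R.~S.~Irving, \emph{Shuffled Verma modules and principal series modules over complex semisimple Lie algebras}, J. London Math. Soc. 48 (1993), 263--277.

\bibitem{james-mathas} G.~James and A.~Mathas, \emph{A $q$-analogue of the Jantzen--Schaper theorem}, Proc. London Math. Soc. 74 (1997), 241--274.

\bibitem{losev} I.~Losev, \emph{Highest weight $\mathfrak{sl}_2$-categorifications II: structure theory}, Trans. Amer. Math. Soc. 367 (2015), 8383--8419.

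\bibitem{marcus} A.~Marcus, \emph{On equivalences between blocks of group algebras: reduction to the simple components}, J. Algebra 184 (1996), 372--396.

\bibitem{miyachi} H.~Miyachi, \emph{Unipotent blocks of finite general linear groups in non-defining characteristic}, Ph.D. thesis, Chiba University, 2001.

\bibitem{puig} L.~Puig, \emph{Alg\`{e}bres de source de certains blocs des groupes de Chevalley}, Ast\'{e}risque 181--182 (1990), 221--236.

\bibitem{rickard} J.~Rickard, \emph{Derived categories and stable equivalence}, J. Pure Appl. Algebra 61 (1989), 303--317.

\bibitem{rouquier-icm} R.~Rouquier, \emph{Derived equivalences and finite dimensional algebras}, Proceedings of the International Congress of Mathematicians (Madrid, 2006), vol.~II; arXiv:math/0603356.

\bibitem{ruhstorfer} L.~Ruhstorfer, \emph{Derived equivalences and equivariant Jordan decomposition}, Represent. Theory 26 (2022), 542--584.

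\bibitem{takeuchi} M.~Takeuchi, \emph{The group ring of $\GL_n(q)$ and the $q$-Schur algebra}, J. Math. Soc. Japan 48 (1996), 259--274.

\bibitem{turner} W.~Turner, \emph{Equivalent blocks of finite general linear groups in non-describing characteristic}, J. Algebra 247 (2002), 244--267.

\bibitem{wong} W.~Wong, \emph{Some perverse equivalences of $\mathrm{SL}(2,q)$ in its defining characteristic}, arXiv:1707.05512.

\end{thebibliography}

\end{document}
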